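\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{defi}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\zb}{{\bar z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Area}{\operatorname{Area}}

\subjclass[2020]{53A10, 53C42, 49Q05}

\begin{document}

\title[Curvature estimates]{Curvature estimates for stable minimal surfaces of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a stable minimal disc in $\R^4$, and more generally a minimal surface with stable universal cover, satisfies $|K|-|K^\perp|\le C/d^2$. Here $K$ and $K^\perp$ are the Gauss and normal curvatures, $d$ is the distance to the boundary, and $C$ is an absolute constant. No bound on area or slope is assumed. This extends Schoen's estimate to codimension two, where the full curvature cannot be bounded. The estimate has the optimal order, and it is false in $\R^5$.
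\end{abstract}
\maketitle

\section{Introduction}

Bernstein's theorem on entire minimal graphs in $\R^3$ has a local form. Heinz \cite{He} bounded the curvature of a minimal graph at the center of a disc of radius $R$ by $C/R^2$. Both results extend from graphs to two-sided stable surfaces. Complete ones are planes, by work of Fischer-Colbrie and Schoen \cite{FS}, do Carmo and Peng \cite{CP}, and Pogorelov \cite{Po}. The local result is Schoen's estimate \cite{Sc},
\begin{equation}\label{schoen}
|K|\le C/d^2,
\end{equation}
where $d$ is the intrinsic distance to the boundary. Since it requires no area bound, it has become one of the basic tools in the study of minimal surfaces in dimension three.

In higher codimension, curvature estimates have been obtained from restrictions on the Gauss map. Jost, Xin and Yang \cite{JXY}, improving a theorem of Chern and Osserman \cite{CO}, estimated the second fundamental form in terms of the slope and the volume growth when the Gauss map has rank at most two. Stability cannot replace such restrictions, because holomorphic curves minimize area and may have arbitrarily large curvature. What stability should give is closeness to a holomorphic curve. Micallef \cite{Mi} proved that a complete, oriented, parabolic, stable minimal surface in $\R^4$ is holomorphic for some orthogonal complex structure. Further theorems of this kind are found in \cite{CKM,EFM,FrS,LW,ST}. These concern complete or closed surfaces. Our subject is the local question: what takes the place of \eqref{schoen} in $\R^4$?

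Let $M$ be a connected immersed minimal surface in $\R^4$, not necessarily complete, with second fundamental form $B$. Let $d(p)\in(0,\infty]$ be the infimum of the lengths of paths that start at $p$ and leave every compact subset of $M$. We write $U_r(p)$ for the intrinsic ball, which is relatively compact if $r<d(p)$. At each point there is an orthonormal tangent basis in which $B_{11}\perp B_{12}$ and
$$\mu_1:=|B_{11}|\ \ge\ \mu_2:=|B_{12}|;$$
see \cite[\S3]{JXY}. The Gauss and Ricci equations give
$$|K|=\mu_1^2+\mu_2^2,\qquad |K^\perp|=2\mu_1\mu_2 .$$
The points with $\mu_1=\mu_2$ are the G-conformal points of \cite{JXY}, and all points of a holomorphic curve are of this kind. Our main result is the following.

\begin{thm}\label{main}
There is an absolute constant $C_0$ such that every immersed minimal surface in $\R^4$ with stable universal cover satisfies
\begin{equation}\label{est}
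\mu_1-\mu_2\le \frac{C_0}{d},\qquad\text{that is,}\qquad |K|-|K^\perp|\le \frac{C_0^2}{d^2}.
\end{equation}
\end{thm}

The hypothesis holds for stable discs. It holds for calibrated surfaces, by Stokes' theorem on the cover. It also holds for covering stable surfaces in the sense of Fraser and Schoen \cite{FrS}, because fundamental groups of surfaces are residually finite. A two-sided stable surface in $\R^3$ has stable universal cover \cite{FS} and $K^\perp=0$, so \eqref{est} contains \eqref{schoen}. For a stable surface in $\R^4$ whose universal cover is unstable, we obtain \eqref{est} only with $d$ replaced by the minimum of $d$ and the injectivity radius.

If $M$ is oriented, its Gauss map has two components $\gamma_\pm:M\to S^2$. Their values are the two orthogonal complex structures for which the oriented tangent plane is a complex line. The stretch factors $|d\gamma_+|$ and $|d\gamma_-|$ are the numbers $\mu_1+\mu_2$ and $\mu_1-\mu_2$ in some order. Thus \eqref{est} bounds one of them at each point. The same one can be used on a ball of definite size.

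\begin{thm}\label{ball}
There are absolute constants $\theta>0$ and $C_1$ with the following property. Let $M$ be as in Theorem \ref{main} and oriented, and let $0<R<d(p)$. Then for one of the two signs
$$\sup_{U_{\theta R}(p)}|d\gamma_\pm|\le \frac{C_1}{R}.$$
\end{thm}

Consequently, at scales $r\ll R$ the surface is holomorphic up to an angle $O(r/R)$, and it minimizes area up to a factor $1+O(r^2/R^2)$. For graphs we get an analogue of Heinz's estimate.

\begin{thm}\label{graph}
Let $f:\{x\in\R^2:|x|<R\}\to\R^2$ be a smooth solution of the minimal surface system with stable graph. Then $\mu_1-\mu_2\le C_0/R$ at $(0,f(0))$.
\end{thm}

In codimension one, \eqref{schoen} follows from the Bernstein theorem by a blow-up argument. That argument does not give \eqref{est}. Rescaling by $\mu_1-\mu_2$ leaves the curvature unbounded, so no smooth limit is available. Rescaling by $|B|$ shows at best that $\mu_1-\mu_2$ is small compared with $\sup|B|$. There are stable discs on which $d\,|B|$ is arbitrarily large while $d\,(\mu_1-\mu_2)$ stays bounded away from zero (Proposition \ref{example}).

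Our proof is direct and uses no compactness argument. To the maps $\gamma_\pm$ on a conformal disc we attach numbers $\kappa_\pm\in[0,1]$, which are values of weighted Bergman kernels. If $\rho$ is the conformal radius, we show that
$$\kappa_+\kappa_-\le\frac{\rho}{d},\qquad \max\{\kappa_+,\kappa_-\}\ge\frac1{20},$$
and that $\rho\,|d\gamma_-|\le C\kappa_+$ whenever $\kappa_-\ge1/20$. The theorems follow from these three inequalities.

Several ingredients are classical. The complexified second variation, and the use of normal projections of constant vectors in it, are due to Micallef \cite{Mi}. The duality for $\bar\partial$ is that of H\"ormander \cite{Ho}; $L^2$ methods were applied to stable surfaces by M.~Li \cite{Li}. The second inequality above was suggested by the $\bar\partial$-approach to the corona problem \cite[Chapter VIII]{Ga}.

In \S2 we fix notation and recall the second variation and the splitting of the Gauss map. In \S3 we derive three bilinear inequalities from stability. Theorems \ref{main} and \ref{ball} are proved in \S4. Graphs and other applications are treated in \S5, and sharpness in \S6.

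\section{Fundamental formulas}

Let $\D_r=\{|z|<r\}\subset\C$ and $\D=\D_1$. In this section and the next, $X:\D\to\R^4$ is a conformal minimal immersion with induced metric $\lambda^2|dz|^2$. All integrals over $\D$, and the norm $\|\cdot\|$ of $L^2(\D)$, refer to the probability measure $dx\,dy/\pi$. The Cauchy--Pompeiu formula then reads
\begin{equation}\label{CP}
\int\frac{\phi_\zb}{z}=-\phi(0)
\end{equation}
for Lipschitz functions $\phi$ with compact support. The letter $C$ denotes absolute constants.

Let $(\cdot,\cdot)$ be the complex bilinear extension of the Euclidean product. The superscripts $T$ and $N$ denote tangential and normal parts. For compactly supported sections $s,t$ of the complexified normal bundle, put
$$Q(s,t)=\frac14\int (s_x^N,t_x^N)+(s_y^N,t_y^N)-(s_x^T,t_x^T)-(s_y^T,t_y^T).$$
This form is symmetric. For real $s$, the second variation of area is $4\pi Q(s,s)$. Since $\int(s_z,t_\zb)=\int(s_\zb,t_z)$, we have Micallef's formula
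\begin{equation}\label{Q}
Q(s,t)=\int (s_\zb^N,t_z^N)-(s_z^T,t_\zb^T).
\end{equation}
If $X$ is stable, then $Q(s,\bar s)\ge0$ for all complex $s$, and hence
\begin{equation}\label{CS}
|Q(s,t)|^2\le Q(s,\bar s)\,Q(t,\bar t).
\end{equation}

We next describe the Gauss map; compare \cite{HO}. For $e=(e_1,e_2)\in\C^2$ let $e^*=(-\bar e_2,\bar e_1)$. Identify $\R^4$ with the fixed set of the conjugation $e\otimes f\mapsto e^*\otimes f^*$ of $\C^2\otimes\C^2$. Then
$$|e\otimes f|=|e||f|,\qquad (e\otimes f,\tilde e\otimes\tilde f)=\det(e,\tilde e)\det(f,\tilde f),$$
and the null vectors are the decomposable tensors. The map $X_z$ is holomorphic, null and nowhere zero. Holomorphic line bundles on $\D$ are trivial, so
\begin{equation}\label{uv}
X_z=u\otimes v,\qquad \lambda=\sqrt2\,|u||v|,
\end{equation}
with holomorphic maps $u,v:\D\to\C^2\setminus\{0\}$. The components of the Gauss map are $\gamma_+=[u]$ and $\gamma_-=[v]$, where $\mathbb{CP}^1$ carries the metric of the unit sphere.

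A line $L\subset\C^2$ defines an orthogonal complex structure $J_L$ on $\R^4$, equal to $i$ on $L\otimes\C^2$ and to $-i$ on $L^\perp\otimes\C^2$. The Hermitian product of $J_LX_z$ with $X_z$ is $i|X_z|^2\cos\dist(L,\gamma_+)$. Therefore the K\"ahler form of $J_L$ satisfies
\begin{equation}\label{angle}
X^*\omega_L=\cos\dist(L,\gamma_+)\,dA,
\end{equation}
where $dA$ is the induced area form. The same holds for the second factor and $\gamma_-$.

Put
$$\hat u=\frac{u^*}{|u|^2},\qquad \xi=\frac{\bar u}{|u|^2},\qquad W_u=\det(u,u'),\qquad a=\frac{|W_u|}{|u|^2},$$
and define $\hat v,\ \eta,\ W_v,\ b$ from $v$ in the same way. Then $\det(u,\hat u)=1$, and differentiation gives
\begin{gather}
u'=(\log|u|^2)_z\,u+W_u\hat u,\qquad \hat u_z=-(\log|u|^2)_z\,\hat u,\qquad \hat u_\zb=-\frac{\overline{W_u}}{|u|^4}\,u,\label{frame}\\
\xi_z=-(\log|u|^2)_z\,\xi,\qquad \xi_\zb=\frac{\overline{W_u}}{|u|^4}\,(-u_2,u_1),\qquad (\log|u|^2)_{z\zb}=a^2.\label{xi}
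\end{gather}
In particular,
\begin{equation}\label{bezout}
\sum_lu_l\xi_l=1,\qquad \sum_lu_l\xi_{l,\zb}=0,\qquad |\xi|=\frac1{|u|},\qquad |\xi_\zb|=\frac a{|u|}.
\end{equation}
The corresponding formulas hold for $v$.

The complexified tangent plane is spanned by $u\otimes v$ and $\hat u\otimes\hat v$. The complexified normal plane is spanned by $\hat u\otimes v$ and $u\otimes\hat v$. The only nonzero products among these four vectors are
\begin{equation}\label{prod}
(u\otimes v,\hat u\otimes\hat v)=1,\qquad (\hat u\otimes v,u\otimes\hat v)=-1 .
\end{equation}

\begin{lem}\label{mu}
We have $|d\gamma_+|=2a/\lambda$, $|d\gamma_-|=2b/\lambda$, and
$$\mu_1+\mu_2=\frac{2\max\{a,b\}}\lambda,\qquad \mu_1-\mu_2=\frac{2\min\{a,b\}}\lambda .$$
\end{lem}

\begin{proof}
The first two formulas express the spherical derivatives of $u_2/u_1$ and $v_2/v_1$. By \eqref{frame},
$$X_{zz}^N=W_u\,\hat u\otimes v+W_v\,u\otimes\hat v.$$
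Up to a factor of modulus one, this vector also equals $\frac12\lambda^2(B_{11}-iB_{12})$. Comparing $|X_{zz}^N|^2$ and $|(X_{zz}^N,X_{zz}^N)|$ in the two expressions gives
$$\mu_1^2+\mu_2^2=\frac{2(a^2+b^2)}{\lambda^2},\qquad \mu_1^2-\mu_2^2=\frac{4ab}{\lambda^2}.$$
Hence $\mu_1=(a+b)/\lambda$ and $\mu_2=|a-b|/\lambda$.
\end{proof}

The group $SU(2)\times SU(2)$ acts on $\R^4$ by rotations. After a rotation, a dilation, and a change $(u,v)\mapsto(cu,v/c)$, we may assume that
\begin{equation}\label{norm}
u(0)=v(0)=(1,0).
\end{equation}
These operations preserve stability and the functions $a$ and $b$.

\section{Stability in codimension two}

For $\varphi,\psi\in C_c^\infty(\D)$ consider the normal fields
$$s[\varphi]=\varphi\,\hat u\otimes v,\qquad t[\psi]=\psi\,u\otimes\hat v .$$
By \eqref{frame},
\begin{align*}
s[\varphi]_\zb&=\varphi_\zb\,\hat u\otimes v-\varphi\,\frac{\overline{W_u}}{|u|^4}\,u\otimes v,\\
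s[\varphi]_z&=\Big(\varphi_z+\varphi\big(\log\tfrac{|v|^2}{|u|^2}\big)_z\Big)\hat u\otimes v+\varphi\,W_v\,\hat u\otimes\hat v .
\end{align*}
The derivatives of $t[\psi]$ are obtained by exchanging the roles of $u$ and $v$. From \eqref{Q} and \eqref{prod} we get
\begin{align}
Q\big(s[\varphi],\overline{s[\varphi]}\big)&=\int\big(|\varphi_\zb|^2-b^2|\varphi|^2\big)\frac{|v|^2}{|u|^2},\label{Q1}\\
Q\big(s[\varphi],s[\tilde\varphi]\big)&=\int\varphi\,\tilde\varphi\,\frac{W_v\overline{W_u}}{|u|^4},\label{Q2}\\
Q\big(s[\varphi],t[\psi]\big)&=\int b^2\varphi\psi-\varphi_\zb\Big(\psi_z+\psi\big(\log\tfrac{|u|^2}{|v|^2}\big)_z\Big).\label{Q3}
\end{align}

For $h,k\in C_c^\infty(\D)$ define
$$\|h\|_u^2=\int\frac{|h_\zb|^2}{|u|^2},\qquad \|k\|_v^2=\int\frac{|k_\zb|^2}{|v|^2}.$$
Since $|z|<1$, we have $\|zh\|_u\le\|h\|_u$ and $\|zk\|_v\le\|k\|_v$.

\begin{lem}\label{trace}
For all $h,k\in C_c^\infty(\D)$,
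$$\sum_{i=1}^2Q\big(s[h\eta_i],\overline{s[h\eta_i]}\big)=\|h\|_u^2,\qquad
\sum_{l=1}^2Q\big(t[k\xi_l],\overline{t[k\xi_l]}\big)=\|k\|_v^2 .$$
\end{lem}

\begin{proof}
By \eqref{bezout} for $v$, the vectors $\eta$ and $\eta_\zb$ are orthogonal in $\C^2$. So
$$\sum_i|(h\eta_i)_\zb|^2=\frac{|h_\zb|^2+b^2|h|^2}{|v|^2},\qquad \sum_i|h\eta_i|^2=\frac{|h|^2}{|v|^2}.$$
The terms containing $b$ cancel in \eqref{Q1}. The second identity follows by symmetry.
\end{proof}

On a stable disc every summand in Lemma \ref{trace} is nonnegative, and is therefore bounded by the right-hand side. By \eqref{CS}, so are the mixed terms. We now write these out. For $i,l\in\{1,2\}$ put
\begin{align*}
\mathcal B_{li}(h,k)&=\int\xi_l\,\big[\,h_\zb\,(k\eta_i)_z+h\,(k\,\eta_{i,\zb})_z\,\big],\\
\mathcal C_{li}(h,k)&=\int k\,\xi_l\,(h\eta_i)_\zb .
\end{align*}

\begin{pro}\label{bilinear}
If $X$ is stable, then for all $h,\tilde h,k\in C_c^\infty(\D)$,
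\begin{align}
|\mathcal B_{li}(h,k)|&\le\|h\|_u\|k\|_v,\label{B}\\
|\mathcal C_{li}(h,k)|&\le2\|h\|_u\|k\|_v,\label{C}\\
\Big|\int h\,\tilde h\,\eta_1^2\,\frac{W_v\overline{W_u}}{|u|^4}\Big|&\le\|h\|_u\|\tilde h\|_u .\label{q}
\end{align}
\end{pro}

\begin{proof}
Put $\nabla k=k_z-k(\log|v|^2)_z$. Equations \eqref{Q3} and \eqref{xi} give
$$-Q\big(s[h\eta_i],t[k\xi_l]\big)=\int\xi_l\,\big[(h\eta_i)_\zb\nabla k-b^2hk\,\eta_i\big].$$
By \eqref{xi} for $v$, we have $\eta_i\nabla k=(k\eta_i)_z$. We also have
$$\eta_{i,z\zb}=-(\log|v|^2)_z\,\eta_{i,\zb}-b^2\eta_i,$$
so that $\eta_{i,\zb}\nabla k-b^2k\eta_i=(k\,\eta_{i,\zb})_z$. Thus the integral equals $\mathcal B_{li}(h,k)$, and \eqref{B} follows from \eqref{CS} and Lemma \ref{trace}.

The product rule gives
$$\mathcal C_{li}(h,k)=\mathcal B_{li}(h,zk)-\mathcal B_{li}(zh,k),$$
which implies \eqref{C}. Finally, by \eqref{Q2} the integral in \eqref{q} equals $Q(s[h\eta_1],s[\tilde h\eta_1])$. We apply \eqref{CS} and Lemma \ref{trace} once more.
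\end{proof}

\section{Curvature estimates}

We continue to work with a conformal minimal immersion $X:\D\to\R^4$.

\begin{defi}
Let $\mathcal A_+$ be the set of maps $\alpha=Fu$, with $F$ holomorphic on $\D$, such that $\|\alpha\|\le1$. Define $\mathcal A_-$ in the same way with $v$. Put
$$\kappa_\pm(z)=(1-|z|^2)\sup_{\alpha\in\mathcal A_\pm}|\alpha(z)| .$$
\end{defi}

By Montel's theorem the suprema are attained and $\kappa_\pm$ are continuous. The mean value inequality gives $\kappa_\pm\le1$. These functions depend only on $\gamma_\pm$ and are not affected by the normalization \eqref{norm}. The norm $\|\alpha\|$ is the conformally invariant $L^2$ norm of the form $\alpha\,dz$. Hence $\kappa_\pm$ do not depend on the conformal parametrization by $\D$, and neither does the conformal radius $\rho=(1-|z|^2)\lambda$. To prove a statement about these quantities at one point, we may therefore assume that the point is $0$ and that \eqref{norm} holds.

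The first of the three inequalities does not use stability.

\begin{pro}\label{product}
At every point, $\kappa_+\kappa_-\le\rho/d$.
\end{pro}

\begin{proof}
We work at $0$. Let $\alpha=Fu\in\mathcal A_+$, $\beta=Gv\in\mathcal A_-$ and $0<R<d(0)$. The function $\zeta=\max\{1-\dist(0,\cdot)/R,\,0\}$, formed with the intrinsic distance, has compact support. It satisfies
$$|\zeta_\zb|\le\frac{\lambda}{2R}=\frac{|u||v|}{\sqrt2R}.$$
Applying \eqref{CP} to $\zeta FG$ gives
$$|F(0)G(0)|\le\frac1{\sqrt2R}\int\frac{|\alpha||\beta|}{|z|}.$$
The function $|\alpha||\beta|=|\alpha\otimes\beta|$ is subharmonic, so its mean value $m(r)$ over $\{|z|=r\}$ is nondecreasing. Consequently
$$\int\frac{|\alpha||\beta|}{|z|}=2\int_0^1m(r)\,dr\le4\int_0^1m(r)\,r\,dr=2\int|\alpha||\beta|\le2 .$$
Therefore $|\alpha(0)||\beta(0)|\le\sqrt2\,|u(0)||v(0)|/R=\rho(0)/R$. Now let $R\to d(0)$.
\end{proof}

When $\kappa_+$ is small, there are good test functions for Proposition \ref{bilinear}. To describe them, fix a smooth nonincreasing function $\tau:[0,1]\to[0,1]$ with $|\tau'|\le2$, equal to $1$ near $0$ and to $0$ near $1$. Put $\chi(z)=\tau(|z|^2)$, so that $|\chi_\zb/z|\le2$. We call $h$ a \emph{probe} if $h=\chi+z\phi$ with $\phi\in C_c^\infty(\D)$. For a probe, $h(0)=1$ and $h_\zb/z$ is smooth. We write
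$$[h]_u^2=\int\frac{|h_\zb/z|^2}{|u|^2},$$
and define $[h]_v$ similarly. Clearly $\|h\|_u\le[h]_u$.

\begin{lem}\label{dual}
Assume \eqref{norm}. The infimum of $[h]_u$ over all probes is $\kappa_+(0)$, and the infimum of $[h]_v$ is $\kappa_-(0)$.
\end{lem}

\begin{proof}
Work in the Hilbert space $L^2(\D,|u|^{-2})$. The first infimum is the distance from $\chi_\zb/z$ to the subspace $\{\phi_\zb:\phi\in C_c^\infty(\D)\}$. By Weyl's lemma, the orthogonal complement of this subspace consists of the functions $\bar F|u|^2$ with $F$ holomorphic and $\|Fu\|<\infty$. The norm of such a function is $\|Fu\|$. By \eqref{CP}, the distance is therefore
$$\sup_{\|Fu\|\le1}\Big|\int F\,\frac{\chi_\zb}z\Big|=\sup_{\|Fu\|\le1}|F(0)|=\kappa_+(0).$$
The second statement is symmetric.
\end{proof}

We can now prove that $\kappa_+$ and $\kappa_-$ are never both small.

\begin{pro}\label{dichotomy}
If $X$ is stable, then at every point
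$$1\le4\kappa_+\kappa_-+9(\kappa_++\kappa_-).$$
In particular, $\max\{\kappa_+,\kappa_-\}\ge1/20$.
\end{pro}

\begin{proof}
We work at $0$ and assume \eqref{norm}. Let $h$ and $k$ be probes, and put
$$H_l=\frac{\delta_{l1}h-\chi u_l}z,\qquad K_i=\frac{\delta_{i1}k-\chi v_i}z\qquad(l,i=1,2).$$
These functions belong to $C_c^\infty(\D)$, because $u_l(0)=\delta_{l1}$ and $v_i(0)=\delta_{i1}$. They satisfy
$$\|H_l\|_u\le\delta_{l1}[h]_u+2,\qquad \|K_i\|_v\le\delta_{i1}[k]_v+2 .$$
Set
$$S_1=\sum_l\mathcal C_{l1}(H_l,k),\qquad S_2=\sum_i\mathcal C_{1i}(h,K_i).$$
By \eqref{C},
\begin{equation}\label{S}
|S_1|\le2([h]_u+4)[k]_v,\qquad |S_2|\le2([k]_v+4)[h]_u .
\end{equation}

On the other hand, \eqref{bezout} gives $\sum_l\xi_lu_l=1$ and $\sum_iv_i(h\eta_i)_\zb=h_\zb$. Since $u$ is holomorphic, it follows that
\begin{align*}
S_1&=\int\frac{k\,\xi_1(h\eta_1)_\zb}z-\int\frac{k\,(\chi\eta_1)_\zb}z,\\
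S_2&=\int\frac{k\,\xi_1(h\eta_1)_\zb}z-\int\frac{\chi\,\xi_1h_\zb}z .
\end{align*}
All these integrals converge absolutely, and the first terms agree. We subtract, and apply \eqref{CP} to $k\chi\eta_1$, which equals $1$ at the origin:
$$S_2-S_1=-1-\int\chi\,\eta_1\frac{k_\zb}z-\int\chi\,\xi_1\frac{h_\zb}z .$$
The last two integrals are bounded by $[k]_v$ and $[h]_u$ respectively. Together with \eqref{S}, this yields
$$1\le4[h]_u[k]_v+9\big([h]_u+[k]_v\big).$$
Lemma \ref{dual} now gives the first assertion. Its right-hand side is less than $1$ if $\kappa_+$ and $\kappa_-$ are both less than $1/20$.
\end{proof}

A lower bound for $\kappa_-$ controls $\gamma_-$ on a conformal disc of fixed size.

\begin{lem}\label{tame}
Assume \eqref{norm} and $\kappa_-(0)\ge1/20$. Then on $\D_{1/80}$ we have $\kappa_-\ge1/41$ and $v_1\ne0$, and the function $g=v_2/v_1$ satisfies $|g|\le1$. On $\D_{1/160}$ we have
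\begin{equation}\label{g}
|g|\le80|z|,\qquad b\le|g'|\le160 .
\end{equation}
\end{lem}

\begin{proof}
Choose $\beta\in\mathcal A_-$ with $|\beta(0)|\ge1/20$. Its Taylor coefficients $c_n\in\C^2$ satisfy $\sum|c_n|^2/(n+1)\le1$. For $|z|\le1/2$ this gives
$$|\beta(z)-\beta(0)|^2\le\sum_{n\ge1}(n+1)|z|^{2n}\le4|z|^2 .$$
Thus $|\beta-\beta(0)|\le|\beta(0)|/2$ on $\D_{1/80}$. As $\beta_2(0)=0$, it follows that
$$|\beta_2|\le|\beta(0)|/2\le|\beta_1|$$
there. This proves the assertions on $\D_{1/80}$. The bounds \eqref{g} follow from the Schwarz lemma, Cauchy's estimate, and the formula $b=|g'|/(1+|g|^2)$.
\end{proof}

The next proposition improves the bound $b(0)\le160$ by the factor $\kappa_+(0)$. It assumes nothing about $\gamma_+$, whose derivative may be arbitrarily large.

\begin{pro}\label{derivative}
Suppose that $X$ is stable and that $\kappa_-\ge1/20$ at a point. Then $\rho\,|d\gamma_-|\le C\kappa_+$ at that point. The same holds with the signs exchanged.
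\end{pro}

\begin{proof}
We work at $0$ and assume \eqref{norm}. Put $r=1/160$, let $g$ be as in Lemma \ref{tame}, and write $\sigma=1+|g|^2$. Fix real cutoff functions $\chi_0,\chi_1\in C_c^\infty(\D_r)$, with $\chi_0=1$ near $0$ and $\chi_1=1$ on the support of $\chi_0$.

\emph{Step 1.} We claim that for every $h\in C_c^\infty(\D)$,
\begin{equation}\label{hardy}
\|\chi_1\,h\,\xi_1\,g'\|\le C\|h\|_u .
\end{equation}
Let $\phi\in C_c^\infty(\D_r)$ and take $k=v_1\sigma^2\phi$. Since $W_v=v_1^2g'$, the formulas \eqref{xi} for $v$ give
$$k\eta_2=\bar g\,\sigma\phi,\qquad k\,\eta_{2,\zb}=\overline{g'}\,\phi .$$
Writing $\Phi=h\,\xi_1\overline{g'}$, we obtain
$$\mathcal B_{12}(h,k)=\int\xi_1h_\zb\,(\bar g\sigma\phi)_z+\int\Phi\,\phi_z .$$
Let $D\phi$ denote the Euclidean gradient. By \eqref{g} and the Poincar\'e inequality, both $\|k\|_v$ and $\|(\bar g\sigma\phi)_z\|$ are at most $C\|D\phi\|$. We apply \eqref{B} to $h$ and to $zh$, and find
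\begin{equation}\label{w1}
\Big|\int\Phi\,\phi_z\Big|+\Big|\int z\,\Phi\,\phi_z\Big|\le C\|h\|_u\|D\phi\| .
\end{equation}
Because $\phi=(z\phi)_z-z\phi_z$, this implies
\begin{equation}\label{w2}
\Big|\int\Phi\,\phi\Big|\le C\|h\|_u\|D\phi\| .
\end{equation}

Let $T$ be the Cauchy transform,
$$T\psi(z)=\int\frac{\psi(\zeta)}{z-\zeta},$$
where the integration variable is $\zeta\in\D$. By Schur's test, its norm on $L^2(\D)$ is at most $2$. For $\psi\in C_c^\infty(\D)$ we have $(T\psi)_\zb=\psi$. Moreover $\|(T\psi)_z\|\le\|\psi\|$, since the Beurling transform is an isometry of $L^2(\C)$. Hence the smooth function $w=\overline{T(\chi_1\Phi)}$ satisfies
$$w_z=\chi_1\overline\Phi,\qquad \|w\|+\|Dw\|\le C\|\chi_1\Phi\| .$$
Using \eqref{w1} with $\phi=\chi_1w$ and \eqref{w2} with $\phi=\chi_{1,z}w$, we get
$$\|\chi_1\Phi\|^2=\int\Phi\,(\chi_1w)_z-\int\Phi\,\chi_{1,z}w\le C\|h\|_u\|\chi_1\Phi\| .$$
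This proves \eqref{hardy}.

\emph{Step 2.} Let $h$ be a probe, and put $E=\eta_1^2W_v=g'/\sigma^2$ on $\D_r$. The function $\chi_0Eh\xi_1$ has the value $g'(0)$ at the origin. So \eqref{CP} gives
\begin{equation}\label{three}
-g'(0)=\int\frac{(\chi_0E)_\zb}z\,h\,\xi_1+\int\chi_0E\,\xi_1\frac{h_\zb}z+\int\frac{\chi_0}z\,E\,h\,\xi_{1,\zb}.
\end{equation}
We have $E_\zb=-2g|g'|^2/\sigma^3$, and $\chi_{0,\zb}$ vanishes near $0$. Hence \eqref{g} implies
$$\big|(\chi_0E)_\zb/z\big|\le C|\chi_1g'| .$$
By \eqref{hardy}, the first integral in \eqref{three} is bounded by $C\|h\|_u$. The second is bounded by $C[h]_u$.

For the third, put $\tilde h=\chi_0u_2/z$. This function is smooth because $u_2(0)=0$, and
$$\|\tilde h\|_u\le\|\chi_{0,\zb}/z\|\le C .$$
By \eqref{xi}, $\xi_{1,\zb}=-u_2\overline{W_u}/|u|^4$. So the third integral is the negative of the integral in \eqref{q}, and it is bounded by $C\|h\|_u$.

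Altogether $|g'(0)|\le C[h]_u$ for every probe $h$. Lemma \ref{dual} gives $|g'(0)|\le C\kappa_+(0)$. Finally, $\rho\,|d\gamma_-|=2|g'|$ at the origin. The statement with the signs exchanged follows by exchanging the two factors of $\C^2\otimes\C^2$.
\end{proof}

Let $Z_\pm=\{\kappa_\pm\ge1/20\}$. On a stable disc these two closed sets cover $\D$, by Proposition \ref{dichotomy}. Propositions \ref{derivative} and \ref{product} give
\begin{equation}\label{onZ}
|d\gamma_\pm|\le\frac{C\kappa_\mp}{\rho}\le\frac{C}{\kappa_\pm d}\le\frac{20C}{d}\qquad\text{on }Z_\pm .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $p\in M$ and $0<R<d(p)$. Passing to the universal cover does not change $d$, so we may assume that $M$ is simply connected and stable. Being noncompact, $M$ is then conformally $\D$ or $\C$. In the second case we replace $M$ by a large coordinate disc containing the closure of $U_{R'}(p)$, where $R<R'<d(p)$. We may thus assume that $M=\D$ and $d(p)>R$.

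The point $p$ lies in $Z_+$ or in $Z_-$. By \eqref{onZ} and Lemma \ref{mu},
$$(\mu_1-\mu_2)(p)=\min\{|d\gamma_+|,|d\gamma_-|\}(p)\le C_0/R .$$
Now let $R\to d(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ball}]
Intrinsic balls in the universal cover project onto intrinsic balls of the same radius. As above, we may therefore assume that $M=\D$ is stable and $d(p)>R$. Then $d>R/2$ on $U_{R/2}(p)$. Take $\theta=10^{-7}$.

If $U_{\theta R}(p)$ is contained in $Z_+$ or in $Z_-$, the assertion follows from \eqref{onZ}. Otherwise, since the ball is connected, it contains a point $q\in Z_+\cap Z_-$. Choose the conformal parameter so that $q=0$. Lemma \ref{tame} applies to both components of the Gauss map. So on $\D_{1/160}$ we have $a,b\le160$ and $\kappa_\pm\ge1/41$. By Proposition \ref{product},
\begin{equation}\label{lam}
\lambda\ge\rho\ge\frac{R}{2\cdot41^2}\qquad\text{on }\D_{1/160}\cap U_{R/2}(p).
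\end{equation}

A path from $q$ of length less than $2\theta R$ stays in $U_{R/2}(p)$. By \eqref{lam}, its Euclidean length before it first leaves $\D_{1/160}$ is at most $4\cdot41^2\,\theta<1/160$. Hence it does not leave $\D_{1/160}$. It follows that $U_{\theta R}(p)\subset\D_{1/160}$. On this ball both $|d\gamma_+|=2a/\lambda$ and $|d\gamma_-|=2b/\lambda$ are bounded by $C/R$.
\end{proof}

\section{Graphical cases and other applications}

\begin{proof}[Proof of Theorem \ref{graph}]
The graph is simply connected, and its projection onto the domain does not increase lengths. Hence $d\ge R$ at $(0,f(0))$, and Theorem \ref{main} applies.
\end{proof}

Letting $R\to\infty$, we find that $ab\equiv0$ on a stable entire graph. Then one of the holomorphic maps $\gamma_\pm$ is constant, and the graph is a holomorphic curve by \eqref{angle}. This recovers a result of Micallef \cite{Mi}. The same reasoning applies to any surface in Theorem \ref{main} that is complete and oriented. At finite scales, the conclusion takes the following form.

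\begin{cor}
Let $M$, $p$ and $R$ be as in Theorem \ref{ball}, and let $r\le\theta R$. There is a constant orthogonal complex structure on $\R^4$ whose K\"ahler form restricts to at least
$$\Big(1-\frac{C_1^2r^2}{2R^2}\Big)\,dA$$
on $U_r(p)$. If $\Omega\subset U_r(p)$ is a compact domain with smooth boundary, and $S$ is any compact oriented surface in $\R^4$ with the same boundary, then
$$\Big(1-\frac{C_1^2r^2}{2R^2}\Big)\Area(\Omega)\le\Area(S).$$
\end{cor}

\begin{proof}
Suppose that the sign in Theorem \ref{ball} is $+$, and let $L=\gamma_+(p)$. Then $\dist(L,\gamma_+)\le C_1r/R$ on $U_r(p)$, so the first assertion follows from \eqref{angle}. By Stokes' theorem and Wirtinger's inequality, $\int_\Omega\omega_L=\int_S\omega_L\le\Area(S)$. This gives the second.
\end{proof}

Where the normal curvature is strictly smaller than the Gauss curvature, we get a bound for all of $B$. It follows from \eqref{est} and the identity $|B|^2=2|K|$.

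\begin{cor}
Let $M$ be as in Theorem \ref{main}, and let $0\le\varepsilon<1$. At every point where $|K^\perp|\le\varepsilon|K|$,
$$|B|^2\le\frac{2C_0^2}{(1-\varepsilon)\,d^2}.$$
\end{cor}

The usual selection argument (compare \cite{CKMa}) extends the estimate to discs of bounded Morse index.

\begin{cor}
Let $M$ be a simply connected minimal surface in $\R^4$ of Morse index at most $n$. There is a set $P\subset M$ of at most $n$ points such that
$$\mu_1-\mu_2\le\frac{8C_0}{\min\{d,\dist(\cdot,P)\}}\qquad\text{on }M\setminus P.$$
\end{cor}

\begin{proof}
Call $p$ \emph{bad} if $(\mu_1-\mu_2)(p)>8C_0/d(p)$. For such $p$, put
$$r(p)=\frac{2C_0}{(\mu_1-\mu_2)(p)}<\frac{d(p)}4.$$
Since $K\le0$ and $M$ is simply connected, the Gauss--Bonnet theorem excludes geodesic loops and bigons. So $U_{r(p)}(p)$ is a disc, and it is unstable by Theorem \ref{main}. At most $n$ of these balls can be pairwise disjoint.

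The radii $r(p)$ have a positive lower bound. Otherwise there would be a sequence of bad points with radii tending to zero. It would leave every compact set, and infinitely many of its balls would be disjoint.

Choose bad points $p_1,p_2,\d,\ldots$ successively, each with ball disjoint from those already chosen, and with radius at most twice the infimum of the radii of all such points. The process ends after at most $n$ steps; let $P$ be the set of chosen points. If $p$ is bad, its ball meets one of the chosen balls. The first such ball has radius at most $2r(p)$. Hence $\dist(p,P)\le3r(p)$, which gives the estimate at $p$. At all other points it holds by definition.
\end{proof}

\section{Discussions}

The holomorphic curves $z\mapsto(z,nz^2)$ show that $\mu_1+\mu_2$ admits no bound in terms of $d$. One might expect $\mu_1-\mu_2$ to be much smaller than $1/d$ at points where $\mu_1+\mu_2$ is much larger than $1/d$. This is not so.

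\begin{pro}\label{example}
For $0<\delta\le1$, let $X:\D\to\R^4$ be the conformal minimal immersion with
$$X_z=u\otimes v,\qquad u=(\delta,z),\qquad v=(1,\delta z/12).$$
Then $X$ is stable, and at the origin
$$d\,(\mu_1+\mu_2)\ge\frac1{\delta^2},\qquad d\,(\mu_1-\mu_2)\ge\frac1{12}.$$
\end{pro}

\begin{proof}
Since $\lambda\ge\sqrt2|z|$, we have $d(0)\ge1/\sqrt2$. At the origin $\lambda=\sqrt2\delta$, $a=1/\delta$ and $b=\delta/12$. The two inequalities follow from Lemma \ref{mu}.

To prove stability, let $\varphi\in C_c^\infty(\D)$ and put $\psi=\varphi_\zb\,\xi$. Then $\|\psi\|=\|\varphi\|_u$ and $\varphi_\zb=\delta\psi_1+z\psi_2$. With the Cauchy transform $T$ of \S4,
$$\varphi=T\varphi_\zb=\delta\,T\psi_1+z\,T\psi_2-\int\psi_2 .$$
Thus $|\varphi|\le|u||T\psi|+\|\psi\|$. As $\delta\le|u|$ and $\int\delta^2|u|^{-4}\le1$, we obtain
\begin{equation}\label{ex1}
\int\frac{\delta^2|\varphi|^2}{|u|^4}\le9\|\varphi\|_u^2 .
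\end{equation}
Every compactly supported real normal field has the form $s+\bar s$ with $s=s[\varphi]$. Here $W_u=\delta$, $W_v=\delta/12$, $|v|\ge1$ and $|u|^2\le2$. So \eqref{Q1}, \eqref{Q2} and \eqref{ex1} give
\begin{align*}
\tfrac12Q(s+\bar s,s+\bar s)&=Q(s,\bar s)+\operatorname{Re}Q(s,s)\\
&\ge\|\varphi\|_u^2-\Big(\frac1{72}+\frac1{12}\Big)\int\frac{\delta^2|\varphi|^2}{|u|^4}\ \ge\ \frac18\|\varphi\|_u^2 .\qedhere
\end{align*}
\end{proof}

The restriction to codimension two is also necessary. The numbers $\mu_1$ and $\mu_2$ are defined in every codimension, but \eqref{est} already fails in $\R^5$.

\begin{pro}
There are area-minimizing discs $M_n\subset\R^5$ and points $p_n\in M_n$ such that $d(p_n)\ge n$, $\mu_1(p_n)=1$ and $\mu_2(p_n)=0$.
\end{pro}

\begin{proof}
Let $Y:\D\to\R^3$ be a conformal parametrization of a minimal graph over a bounded convex domain $G$, with principal curvatures $\pm1$ at $Y(0)$. A small piece of a catenoid will do. The graph is calibrated by a closed $2$-form $\omega$ of comass one on $G\times\R$. Let $M_n$ be the image of
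$$z\mapsto(Y(z),nz^3)\in\R^3\times\C,$$
and let $p_n$ be the image of $0$. Then $d(p_n)\ge n$, and the second fundamental form at $p_n$ is that of $Y$.

Consider the closed form $\omega+dx^4\wedge dx^5$. On unit vectors $e=(e',e'')$ and $f=(f',f'')$ of $\R^3\times\C$, its value is at most $|e'||f'|+|e''||f''|\le1$. It restricts to the area form of $M_n$, because both components of the parametrization are conformal and positively oriented. So $M_n$ is calibrated in the convex set $G\times\R\times\C$. The nearest-point projection onto a compact convex subset does not increase area, so every compact piece of $M_n$ minimizes area in $\R^5$.
\end{proof}

Finally, simple connectivity enters the proof through the coordinate $z$, a bounded holomorphic function on the whole surface. It is the multiplier in \eqref{C} and \eqref{w1}, and it supplies the Cauchy kernel in Proposition \ref{product}. Stability in codimension two need not pass to coverings, so our argument does not decide whether \eqref{est} holds for all oriented stable surfaces in $\R^4$.

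\end{document}
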